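\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\epsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\Hi}{\mathbf H}
\newcommand{\nn}{\mathbf n}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title{Overturning of Smooth Perturbations of a Circular Vortex Patch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there are Euler vortex patches arbitrarily close to a disk, in any $C^k$ norm, whose boundaries overturn in finite time. We construct a linearly stable, quasi-periodic patch near the disk that is in exact resonance with the short waves on its boundary. These waves then steepen as in the inviscid Burgers equation, however small they are. For the Rankine vortex, this shows that smallness in a Sobolev norm of the boundary cannot prevent the onset of filamentation.
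\end{abstract}

\noindent\textbf{Key words.} Vortex patches, filamentation, wave breaking, resonance, small divisors.

\noindent\textbf{AMS subject classifications.} 35Q31, 76B47, 37K55.

\section{Introduction}

We study a planar vortex patch $D(t)$ with vorticity $2$. If $z(\alpha,t)\in\mathbb C$ is a counterclockwise parametrization of $\partial D(t)$ by fluid particles, then
\begin{equation}\label{cd}
z_t=-\K z_\alpha,\qquad
\K F(\alpha)=\frac1\pi\int_0^{2\pi}\log|z(\alpha)-z(\tilde\alpha)|\,F(\tilde\alpha)\,d\tilde\alpha .
\end{equation}
A smooth patch has a unique evolution, which is smooth for all times \cite{chemin,bc}. The unit disk, or Rankine vortex, is the solution $z=e^{i(\alpha+t)}$, and it is stable in $L^1$ \cite{sv}. Dritschel \cite{dritschel} found numerically that waves on its boundary, however shallow, steepen, overturn and shed filaments. We prove the following result.

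\begin{theorem}\label{main}
For every integer $k\ge1$ and every $\delta>0$ there is a $\pi$-periodic function $\eta\in C^\infty(\mathbb R)$ with $\|\eta\|_{C^k}<\delta$ such that the patch with initial boundary $r=1+\eta(\vartheta)$ is, at some later time, not star-shaped with respect to any point.
\end{theorem}

For $k\ge2$ and small $\delta$, the initial patch is strictly convex. The slope of its radial graph becomes infinite in finite time, although the curve stays smooth. Thus, the Rankine vortex is unstable from every Sobolev norm of the boundary to the Lipschitz norm.

Earlier work on this problem is of three kinds. Weakly nonlinear theory gives a cubic equation for the waves \cite{dritschel,biello,cdg}, for which there is numerical evidence of blow-up \cite{dcg}. Shallow waves of size $\delta$ are known to persist for times of the order $\delta^{-2}$, both in the Burgers--Hilbert model \cite{hi} and on Euler fronts \cite{hmsz}. Second, perimeter growth has been proved for patches that are close to a disk in area but have holes or long arms \cite{dej,brownfield}. Third, there are patches near the disk that lose $C^2$ regularity \cite{kl} or $C^1$ regularity \cite{chhmm} instantly. These last results use the ill-posedness of \eqref{cd} in the endpoint spaces. We know of no previous proof of overturning from data that are close to the disk in $C^2$.

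The mechanism is a resonance. Near a particle on the boundary of a smooth patch, a short wave $m$ approximately satisfies
\[
m_t+g(t)\,mm_\alpha=-\Hi m,
\]
where $\Hi$ is the Hilbert transform and $g$ is determined by the patch. All linear waves have frequency one. For the disk $g=1$, and the quadratic term averages to zero. If $g$ contains the frequency one, however, then the average is a Burgers equation.

Three obstacles stand in the way of a proof. First, we need a stable patch near the disk for which this resonance is exact for all times. Nonlinear waves on the disk have frequencies below one, while Love's linear waves on an ellipse \cite{love} have frequencies slightly above one. We balance the two effects in Section~\ref{sec:res}. The resulting amplitude is fixed by the eccentricity, so we cannot use the quasi-periodic patches of \cite{bhm}, which are small perturbations of a fixed ellipse.

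Second, cubic terms detune the resonance long before the slope is of order one. We therefore divide the slope among many widely separated scales, each of which is almost linear. Layered data of this kind are used in \cite{cmz}, and a scale-by-scale equation for the tangent of a patch appears in \cite{chhmm}. In our case that equation has an explicit solution, which overturns.

Third, layered data are large in $C^k$. We solve the equation backward from them, for a very long time, and show that they relax like a rarefaction wave. The profile is modeled on the flat self-similar solutions of the Burgers equation (see \cite{cgm}). The quadratic term loses a derivative, and we use the technique of Hunter and Ifrim \cite{hi} of absorbing this loss in a change of the spatial variable.

The theorem concerns specially chosen data. We do not prove that typical perturbations overturn, we obtain no useful bound on the overturning time, and we do not follow the filament afterwards.

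\section{Proof of the Theorem}

We write $\tau=z_\alpha=Je^{i\theta}$. Primes denote spatial derivatives, tildes denote evaluation at the integration variable, and $\Hi$ has symbol $-i\operatorname{sgn}q$. All of our curves satisfy $z(\alpha+\pi)=-z(\alpha)$, so they are determined by $\tau$.

\subsection{Coordinates near a moving boundary}

Equation \eqref{cd} says that $i\bar z_t$ extends holomorphically outside the patch and vanishes at infinity, while $\bar z-i\bar z_t$ extends holomorphically inside. Differentiating the Plemelj formula for this splitting along the curve, we get
\begin{equation}\label{tau}
\bar\tau_t=-\frac i2\bar\tau-\frac{\tau}{2\pi}\T(\tau),\qquad
\T(\tau)=\mathrm{p.v.}\int\frac{\bar\tau(\tilde\alpha)}{z-\tilde z}\,d\tilde\alpha .
\end{equation}

Fix a smooth solution $z_*$. Let $\Phi(\alpha,y,t)$ be the point on the inward normal at $z_*(\alpha,t)$, with $y$ normalized so that $\Phi$ preserves area. Then $\Phi_y=i\tau_*/J^2$ at $y=0$. If a second patch with the same area is bounded by the graph $y=m(\alpha,t)$, then $m$ has mean zero and its particles satisfy $\alpha_t=\Psi_y$, $y_t=-\Psi_\alpha$, where
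\[
\Psi=\Psi_*+\frac1\pi\int\!\!\int_0^{m(\tilde\alpha)}\log|\Phi(\alpha,y)-\Phi(\tilde\alpha,\tilde y)|\,d\tilde y\,d\tilde\alpha,\qquad \Psi_*=O(y^2).
\]
Hence $m_t+\partial_\alpha[\Psi(\alpha,m)]=0$. Taylor expansion gives the following equations for the graph and for a particle on it:
\begin{align}
m_t+\bigl(\K m+\tfrac12gm^2+m\D m+\tfrac12\D^*(m^2)\bigr)'&=O(m^3),\label{graph}\\
\alpha_t&=gm+\D m+O(m^2).\label{particle}
\end{align}
Here $\K$ is evaluated on $z_*$, and $\D$ has the smooth kernel $\pi^{-1}\partial_y\log|\Phi(\alpha,y)-\Phi(\tilde\alpha,0)|_{y=0}$. The operator $\partial_\alpha\K-\Hi$ also has a smooth kernel.

The coefficient $g$ is the mean of the one-sided values of $\partial_y^2\Psi_*$. Indeed, these values differ by $2/J^2$, and this jump is canceled by the local contributions $m|m|/(2J^2)$ and $|m|/J^2$ of the layer to $\Psi$ and $\Psi_y$. The mean of the one-sided velocity gradients has the form $v\mapsto iv/2+B\bar v$. Applying it to $\tau_*$ and $i\tau_*$ gives
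\begin{equation}\label{g}
g=(2\theta_t-1)/J^2 .
\end{equation}
In particular, a variation $\delta z=\tau_*(X+iy/J^2)$ satisfies
\begin{equation}\label{lin}
y_t+(\K y)'=0,\qquad X_t=gy+\D y .
\end{equation}
We also need a crude estimate. If $\|m\|_\infty\le A\ll1$, then the formula for $\Psi$ gives
\begin{equation}\label{crude}
\|m_t+(\K m)'\|_{H^{-1}}\lesssim A^2|\log A| .
\end{equation}

Let $L_1y=\int|z_*|^2y\,d\alpha$ and $L_2y=\int\psi_*y\,d\alpha$, where $\psi_*$ is the stream function of $z_*$ on its boundary. Up to constant factors, these are the first variations of the angular impulse and the energy. The remainders in both expansions are $O(A^2)$.

\subsection{Reduction to three propositions}

The first proposition is proved in Section~\ref{sec:res}.

\begin{proposition}\label{base}
There are solutions
\[
z_*=e^{i(\alpha+\Omega t)}Z(2\alpha+\omega_1t,\;n\alpha+t),
\]
with $n$ a fixed even integer and $Z$ analytic on $\mathbb T^2$ with real Fourier coefficients, such that $Z-1$ is arbitrarily small in any $C^r$ norm and the following hold.
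\begin{enumerate}
\item[(a)] There is $a>0$ such that $\int_0^tg(0,t')e^{it'}dt'=-at+O(1)$.
\item[(b)] On $\pi$-periodic functions with mean zero, the solution operator $\U(t,t')$ of $y_t+(\K y)'=0$ has norm $O(1+|t-t'|)$ in $H^{-1}$. If $y_t+(\K y)'=F$ on $[-T,0]$, then
\[
\sup_t\|y\|_{H^{-1}}\lesssim\|y(0)\|_{H^{-1}}+(1+T)\sup_t\bigl(\|F\|_{H^{-1}}+|L_1y|+|L_2y|\bigr).
\]
\end{enumerate}
\end{proposition}

Fix such a solution and put $\beta=1/(4k+4)$. Given $\eps>0$, an integer $N$ and a small $h>0$, define
\begin{equation}\label{data}
p(\alpha)=\frac\eps N\sum_{j=1}^N\Bigl(1+\frac{\sin^2\alpha}{\lambda_j^2}\Bigr)^{-(1-\beta)/2},\qquad
\lambda_j=h\,|\log h|^{1-j}.
\end{equation}
Let $m_0$ be the odd function whose derivative is $p$ minus its mean. Let $z$ be the solution with $z(\alpha,0)=\Phi(\alpha,m_0(\alpha),0)$.

\begin{proposition}\label{forward}
There are arbitrarily small values of $\eps$ for which one can choose $N$ and $t_1>0$ so that $\im(\bar z\tau)<0$ at $(\alpha,t)=(0,t_1)$ for all small $h$.
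\end{proposition}

\begin{proposition}\label{backward}
There is $\eps_0>0$ with the following property. For $\eps<\eps_0$, any $N$ and all small $h$, there is $T>0$ such that the boundary at time $-T$ is a graph $y=m(\alpha)$, and $\|m\|_{C^{k+1}}\to0$ as $h\to0$.
\end{proposition}

These results imply Theorem~\ref{main}. Choose $z_*$ close to the circle, then $\eps<\eps_0$ and $N$ as in Proposition~\ref{forward}, and finally $h$ small. The patch at time $-T$ is a smooth radial graph with $\|\eta\|_{C^k}<\delta$. At time $t_1$ it is not star-shaped with respect to the origin. The set of points about which a domain is star-shaped is convex, and our patch is centrally symmetric, so this set is empty.

\subsection{Cauchy integrals}

Given a center $x_0$ and a scale $\lambda\le1$, put $\langle\alpha\rangle=\lambda+|\sin(\alpha-x_0)|$. Let $S^\gamma_\lambda$ be the space with norm
\[
\|F\|_{\gamma,\lambda}=\sup_\alpha\,(\langle\alpha\rangle/\lambda)^\gamma\,\bigl\|F(\alpha+\tfrac12\langle\alpha\rangle\,\cdot\,)\bigr\|_{C^{k,1/2}[-1,1]} .
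\]
Then $S^\gamma_{\lambda'}\subset S^0_\lambda$, with a uniform bound, if $\lambda\le\lambda'$ and $\gamma\ge0$. We define $S^\gamma(\mathbb R)$ in the same way with $\lambda=1$ and $\langle x\rangle=1+|x|$. Let
\[
C_zG=\mathrm{p.v.}\int\frac{\tilde G}{z-\tilde z}\,d\tilde\alpha,\qquad
C_z(F;G)=\mathrm{p.v.}\int\frac{(F-\tilde F)\tilde G}{(z-\tilde z)^2}\,d\tilde\alpha .
\]

\begin{lemma}\label{cauchy}
Suppose that $0<\gamma<1$, $|z-\tilde z|\ge c|e^{i\alpha}-e^{i\tilde\alpha}|$ and $\|\tau\|_{0,\lambda}\le1/c$. Then, uniformly in $\lambda$,
\begin{align*}
\|C_zG\|_{\gamma,\lambda}&\lesssim\|G\|_{\gamma,\lambda},\\
\|C_z(F;G)\|_{\gamma,\lambda}&\lesssim\min\bigl(\|F'\|_{\gamma,\lambda}\|G\|_{0,\lambda},\ \|F'\|_{0,\lambda}\|G\|_{\gamma,\lambda}\bigr).
\end{align*}
The same estimates hold on the line.
\end{lemma}

\begin{proof}
Fix $\alpha$, put $\rho=\langle\alpha\rangle$, and cut the integral smoothly at $|\tilde\alpha-\alpha|\sim\rho$. After rescaling, the inner part is bounded by the classical H\"older estimate for Cauchy integrals on a $C^{k+1,1/2}$ arc (see \cite[Chapter 8]{mb}).

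In the outer part, write $d=|\alpha-\tilde\alpha|$. We have
\[
|\tilde G|\le(\lambda/\langle\tilde\alpha\rangle)^\gamma\|G\|_{\gamma,\lambda},\qquad
|F-\tilde F|\lesssim d\,(\lambda/d)^\gamma\|F'\|_{\gamma,\lambda},
\]
the latter because $\gamma<1$. The integrals of $d^{-1}(\lambda/\langle\tilde\alpha\rangle)^\gamma$ and $d^{-1}(\lambda/d)^\gamma$ over $d\gtrsim\rho$ are $O((\lambda/\rho)^\gamma)$. Derivatives in $\alpha$ fall only on $z(\alpha)$ and $F(\alpha)$, and each costs a factor $\rho^{-1}$.
\end{proof}

The derivative of $\T$ in the direction $W$ is $C_z\bar W-C_z(\int W;\bar\tau)$. Thus $W\mapsto\T(\tau+W)-\T(\tau)$ is a holomorphic map of the pair $(W,\bar W)$ on $S^\gamma_\lambda$. Its bounds are uniform as long as the hypotheses of the lemma hold for the curves with tangent $\tau+\zeta W$, $0\le\zeta\le1$.

\subsection{Overturning}

We prove Proposition~\ref{forward}. Here $x_0=0$.

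\emph{A single layer.} Let $\sigma(t)$ be a nonvanishing $C^1$ function, which represents the tangent produced by the larger scales. Subtracting \eqref{tau} for $\sigma$ from \eqref{tau} for $\sigma+W$ leads to the following equation on the line:
\begin{align}
\bar W_t={}&-\frac i2\bar W+\frac W\sigma\Bigl(\bar\sigma_t+\frac i2\bar\sigma\Bigr)\nonumber\\
&-\frac{\sigma+W}{2\pi}\,\mathrm{p.v.}\int\Bigl[\frac{\bar\sigma+\bar W(\tilde x)}{\sigma(x-\tilde x)+\int_{\tilde x}^xW}-\frac{\bar\sigma}{\sigma(x-\tilde x)}\Bigr]d\tilde x .\label{layer}
\end{align}
By Lemma~\ref{cauchy}, this is a smooth ODE near $W=0$ in $S^{1-\beta}(\mathbb R)$. Its linearization is
\[
\sigma\bar W_t-\bar\sigma_tW=-c+i\Hi c,\qquad c=\im(\bar\sigma W),
\]
whose imaginary part is $c_t=-\Hi c$.

Put $\sigma_*=\tau_*(0,t)$, $\nu_0=\Phi_y(0,0,0)$ and $U=(1+x^2)^{-(1-\beta)/2}$. Suppose that $W=\nu_0U$ at $t=0$ and $\im(\bar\sigma(0)\nu_0)=1$. Then $c=U\cos t-(\Hi U)\sin t$. Since $U$ is even, the value $\nu(t)$ of the linear solution at $x=0$ satisfies
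\begin{equation}\label{nu}
\sigma\bar\nu_t-\bar\sigma_t\nu=-e^{-it},\qquad \nu(0)=\nu_0 .
\end{equation}
Denote the solution of \eqref{nu} by $\mathcal L[\sigma]$. The left-hand side of \eqref{nu} is unchanged when a real multiple of $\nu$ is added to $\sigma$. Therefore, the solution of $d\sigma/d\zeta=\mathcal L[\sigma]$ starting at $\sigma_*$ is the straight line $\sigma_*+\zeta\mathcal L[\sigma_*]$, as long as this function does not vanish. Substitution in \eqref{nu}, with \eqref{g}, shows that this line is
\begin{equation}\label{line}
\sigma_*\Bigl(1+\zeta\Gamma(t)+i\zeta\frac{\cos t}{J^2}\Bigr),\qquad \Gamma(t)=\int_0^tg(0,t')\cos t'\,dt'=-at+O(1).
\end{equation}

There are arbitrarily large zeros $t_2$ of $\cos t$ at which $\Gamma$ is negative and smaller than at all earlier positive zeros. Choose $-1/\eps$ slightly larger than $\Gamma(t_2)$. Then \eqref{line} does not vanish for $0\le t<t_2$ and $0\le\zeta\le\eps$. For $\zeta=\eps$, its direction tends to that of $-\sigma_*$ as $t\uparrow t_2$. Fix $t_1<t_2$ so that its product with $\bar z_*(0,t_1)$ has negative imaginary part at $t_1$. Note that $\eps\to0$ as $t_2\to\infty$.

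\emph{Many layers.} Put $\sigma_0=\sigma_*$. Let $W_j$ solve \eqref{layer} with $\sigma=\sigma_{j-1}$ and initial data $(\eps/N)\nu_0U$, and put $\sigma_j(t)=\sigma_{j-1}(t)+W_j(0,t)$. The condition $\im(\bar\sigma_j(0)\nu_0)=1$ is preserved. While $\sigma_{j-1}$ stays in a small $C^1[0,t_1]$-neighborhood of the segment \eqref{line}, we have $W_j=O(1/N)$ and
\[
\sigma_j=\sigma_{j-1}+\frac\eps N\mathcal L[\sigma_{j-1}]+O(N^{-2})\quad\text{in }C^1[0,t_1].
\]
This is Euler's method for a smooth ODE, so $\sigma_N$ converges to the endpoint of the segment. Fix $N$ so large that $\im(\bar z_*\sigma_N)<0$ at $(0,t_1)$ and $\sup|W_j|\le\frac14\min|\sigma_{j-1}|$ for every $j$.

\emph{The limit $h\to0$.} Let $z^j$ be the solution whose data contain only the first $j$ terms of \eqref{data}, so that $z^0=z_*$. We prove by induction that, on $[0,t_1]$ and uniformly for small $h$:
\begin{enumerate}
\item[(i)] $z^j$ satisfies the chord-arc condition of Lemma~\ref{cauchy};
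\item[(ii)] $\tau^j-\tau^{j-1}$ and its time derivative are bounded in $S^{1/2}_{\lambda_j}$;
\item[(iii)] $\tau^j(0,\cdot)\to\sigma_j$ in $C^1$ as $h\to0$.
\end{enumerate}

Assume these statements below $j$. Then $\tau^{j-1}$, $\tau^{j-1}_t$ and, by \eqref{tau}, $\T(\tau^{j-1})$ are bounded in $S^0_{\lambda_j}$. Since $\lambda_j/\lambda_{j-1}\to0$, the first two converge, in the variable $x=\alpha/\lambda_j$ and locally in $C^{k,1/2}$, to $\sigma_{j-1}$ and its derivative.

Let $W^h$ be $W_j(\alpha/\lambda_j,t)$, cut off to $|\alpha|\le1$ and extended antiperiodically. It is bounded in $S^{1-\beta}_{\lambda_j}$. The curves with tangent $\tau^{j-1}+\zeta W^h$ are uniformly chord-arc. To see this, fix $L$ large. If both points are within $L\lambda_j$ of the same center, use $|W_j|\le\frac14|\sigma_{j-1}|$. Otherwise, the difference quotient of $\int W^h$ is $O(L^{\beta-1})$.

Insert $\tau^{j-1}+W^h$ in \eqref{tau}. By Lemma~\ref{cauchy}, the residual is bounded in $S^{1-\beta}_{\lambda_j}$, so its $S^{1/2}_{\lambda_j}$ norm in the region $\langle\alpha\rangle\ge L\lambda_j$ is $O(L^{\beta-1/2})$. In the region $\langle\alpha\rangle\le L\lambda_j$ it tends to zero, by \eqref{layer}, the local convergence above, and the uniform bound on the tails of the integrals. Hence it tends to zero in $S^{1/2}_{\lambda_j}$. The initial values of $\tau^j-\tau^{j-1}$ and $W^h$ differ by $o(1)$ in this space, because the $j$th term of $m_0$ is $O(\lambda_j^{1-\beta})$. Lemma~\ref{cauchy} and Gronwall's inequality now give $\tau^j-\tau^{j-1}-W^h\to0$ in $C^1([0,t_1];S^{1/2}_{\lambda_j})$, which proves (i)--(iii).

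Finally, (ii) implies that $z^N-z_*\to0$ uniformly. Together with (iii), this proves Proposition~\ref{forward}.

\subsection{One step of the backward flow}

From now until the end of this section, constants depend only on $k$ and $z_*$. In particular, they must not depend on $N$, so we use norms that sum over scales.

Fix a center $x_0$ and a dyadic inner radius $\lambda$. For dyadic $r\in(\lambda,1]$ let $I_r=\{r/2\le|\alpha-x_0|\le2r\}$, and let $I_\lambda=\{|\alpha-x_0|\le2\lambda\}$. For a $\pi$-periodic or antiperiodic function $F$, let $E_r(F)$ be its distance from the constants in $C^{k,1/2}(I_r)$, with $I_r$ rescaled to unit size. The same constant is used on both components of $I_r$. For $r=1$ we use the full norm instead. Define
\[
\Sigma_r(F)=\sum_{r'\ge r}E_{r'}(F),\qquad \|F\|_*=\Sigma_\lambda(F),\qquad \|F\|_w=\sup_r\frac{\Sigma_r(F)}{w(r)} .
\]
We only use weights with $w(r')\lesssim w(r)\lesssim(r'/r)^{1-\beta}w(r')$ for $r<r'$. The rescaled norm of $F$ on $I_r$ is $O(\Sigma_r(F))$, and it follows that
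\begin{equation}\label{prod}
\Sigma_r(FG)\lesssim\Sigma_r(F)\,\Sigma_r(G).
\end{equation}

\begin{lemma}\label{sum}
We have
\[
\|\Hi F\|_w\lesssim\|F\|_w,\qquad \|([F,\Hi]G')'\|_w\lesssim\|F'\|_*\|G'\|_w .
\]
For small $\|W\|_*$, the map $W\mapsto\T(\tau_*+W)-\T(\tau_*)$ is holomorphic, with norm $O(\|W\|_w)$.
\end{lemma}

\begin{proof}
Put $\gamma=1-\beta/2$. Let $c_r$ be the constants in the definition of $E_r$, with $c_1=0$. Let $\chi_r$ be a cutoff that equals one for $|\alpha-x_0|\le r/2$ and vanishes for $|\alpha-x_0|\ge r$. The differences $\chi_r(F-c_r)-\chi_{r/2}(F-c_{r/2})$, extended by symmetry, and the two end terms give a decomposition
\[
F=\sum_rF_r,\qquad \|F_r\|_{\gamma,r}\lesssim E_r(F)+E_{r/2}(F).
\]
Conversely, $E_\rho(F_r)\lesssim\min(\rho/r,(r/\rho)^\gamma)\|F_r\|_{\gamma,r}$ for any $F_r\in S^\gamma_r$. Since $\gamma>1-\beta$,
\[
\Bigl\|\sum F_r\Bigr\|_w\lesssim\sup_\rho\frac1{w(\rho)}\sum_{r\ge\rho}\|F_r\|_{\gamma,r}.
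\]

For $\Hi$, apply Lemma~\ref{cauchy} with $z=e^{i\alpha}$ to each piece. The derivative of $[F,\Hi]G'$ is $F'\Hi G'$ plus a multiple of $e^{i\alpha}C_z(F;e^{i\alpha}G')$. Decompose $F'$ and $G'$, subtracting its mean from each piece. The pieces at scales $r$ and $r'$ produce an element of $S^\gamma_{\min(r,r')}$ bounded by the product of their norms, and summation gives the estimate.

For $\T$, add the pieces $W_r$ in order of decreasing scale. The tangent $\tau_*+\sum_{r'>r}W_{r'}$ is close to $\tau_*$ in $S^0_r$, so adding $W_r$ changes $\T$ by $O(\|W_r\|_{\gamma,r})$ in $S^\gamma_r$.
\end{proof}

\begin{lemma}\label{step}
There are constants $C,c_0>0$ with the following property. Suppose that $f\le w\le w_0$ and $\sum_rr\,w(r)\lesssim f$. Let $t_0\in2\pi\mathbb Z$, $\Delta\in2\pi\mathbb N$ and $M\ge1$, with $\Delta^CMw_0\le c_0$. Suppose that the boundary at time $t_0$ is the graph of a smooth function $m$ with mean zero and $\|m'\|_w\le M$.

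Then it is a graph of height $O(\Delta^CMf)$ on $[t_0-\Delta,t_0]$. The particle at $(\alpha,m(\alpha))$ moves to
\[
\bigl(\alpha+X,\ \U(t_0-\Delta,t_0)m+Y\bigr)
\]
at time $t_0-\Delta$, where $\|X'\|_w+f^{-1}\|X\|_\infty\lesssim\Delta^CM$ and
\begin{gather*}
\|X'-a\Delta m'\|_*\lesssim\eta,\qquad \|Y'\|_w\lesssim M\eta,\\
\eta=Mw_0+\Delta^CM^2\bigl(w_0^2+|x_0|w_0+f\bigr).
\end{gather*}
\end{lemma}

\begin{proof}
Write the solution as $\Phi(\alpha+X,y,t)$, and give $v=(X,y)$ the norm
\[
\|v\|=\|X'\|_w+\|y'\|_w+f^{-1}(\|X\|_\infty+\|y\|_\infty).
\]
We have $\|F\|_*\lesssim\|F\|_\infty+f\|F'\|_w$ and $\|F\|_w\le f^{-1}\|F\|_*$. Since $\Phi$ is analytic, \eqref{prod} and Lemma~\ref{sum} show that \eqref{tau} is an ODE for $v$. Its right-hand side is holomorphic and $O(\|v\|)$ on a ball of radius $c/w_0$, and its linear part is \eqref{lin}.

Duhamel's formula and Proposition~\ref{base}(b) give
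\begin{equation}\label{R}
\U(t,t')=e^{-(t-t')\Hi}+R(t,t'),\qquad \|R\|_{H^{-1}\to H^r}\lesssim_r\Delta^2\quad\text{for }|t-t'|\le\Delta .
\end{equation}
The mean of $y$ is conserved by \eqref{lin} and acts as a smooth forcing. Thus the linear flow has norm $O(\Delta^C)$. It follows that the nonlinear flow is holomorphic and $O(\Delta^C\|v\|)$ on a ball of radius $c\Delta^{-C}/w_0$. By Cauchy's estimates, its quadratic part at $(0,m)$ is $O(\Delta^Cw_0M^2)$, and the higher terms are $O(\Delta^Cw_0^2M^3)$. The boundary remains a graph because $\|X'\|_*$ is small. We still have to compute the linear part of $X$ and the quadratic part of $Y$.

Put $m_1=\U(t,t_0)m$, $m^t=m\cos t-(\Hi m)\sin t$ and $V=gm_1+\D m_1$. Both $m_1-m^t$ and $\D m_1$ are $O(\Delta^2Mf)$ in every $C^r$ norm. On $I_r$, the function $g-g(0,t)$ is $O(|x_0|+r)$. Hence
\[
V=g(0,t)m^t+V_1,\qquad \|V_1'\|_*\lesssim\Delta^2M(|x_0|w_0+f).
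\]
The linear part of $X$ is $\int_{t_0}^{t_0-\Delta}V\,dt$. By Proposition~\ref{base}(a), the first term of $V$ contributes $(a\Delta+O(1))m+O(1)\Hi m$. This proves the estimate for $X$.

The quadratic term in \eqref{graph} is $Vm_1'+Q$, where
\[
Q=\tfrac12g'm_1^2+m_1(\D m_1)'+\tfrac12(\D^*(m_1^2))',\qquad \|Q'\|_w\lesssim\Delta^CM^2f .
\]
Evaluating the new graph at $\alpha+X$, we find that the quadratic part of $Y$ is
\[
\int_{t_0}^{t_0-\Delta}\Bigl\{V(t)\,m_1'(t_0-\Delta)-\U(t_0-\Delta,t)\bigl(Vm_1'+Q\bigr)(t)\Bigr\}\,dt .
\]
Dropping $Q$ and every term that contains $R$ changes the derivative of this expression by $O(\Delta^CM^2f)$ in the norm $\|\cdot\|_w$. What remains is
\[
\int_{t_0}^{t_0-\Delta}\sin t\;[V,\Hi]\,(m^t)'\,dt .
\]
The contribution of $V_1$ is bounded by Lemma~\ref{sum}. For the other term, write $m^t=\re(e^{it}\psi)$ with $\psi=m+i\Hi m$. Since $\psi$ has only positive frequencies, $[\psi,\Hi]\psi'=0$. Therefore $[m^t,\Hi](m^t)'=[m,\Hi]m'$ is independent of $t$. Its coefficient $\int g(0,t)\sin t\,dt$ is $O(1)$, so this term contributes $O(M^2w_0)$.
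\end{proof}

\subsection{Backward estimates}

We prove Proposition~\ref{backward}. Put $f=h^{1-2\beta}$. We apply Lemma~\ref{step} at times $-s_j$, where $s_0=0$ and $s_{j+1}=s_j+\Delta_j$. We stop at the first $s_j\ge h^{-1+3\beta}$, and call it $T$. Thus $Tf\sim h^\beta$. At the $j$th step, put
\[
\Lambda_j=1+as_jp,\qquad w_0\sim\frac{\eps}{1+as_j\eps}+f,\qquad M\sim\log(2+as_j\eps),\qquad \Delta_j\sim w_0^{-c}.
\]
We fix $c>0$ so small that $\Delta_j^C\lesssim w_0^{-1/4}$ and, for small $h$, $\Delta_j^CM^3\le h^{-\beta/8}$. The smallness condition in Lemma~\ref{step} then holds if $\eps_0$ and $h$ are small.

Let $m_j$ be the graph at time $-s_j$, and let $x_j(\xi)$ be the $\alpha$-coordinate of the particle that is at $\alpha=\xi$ at time zero. We separate the smooth part of the graph by setting
\[
B_j=\sum_{i<j}R(-s_{i+1},-s_i)\,m_i,\qquad u_j=(m_j-B_j)\circ x_j .
\]
For functions of $\xi$ we use the center $0$ and an inner radius comparable to $\lambda_N$. Each term in \eqref{data} satisfies $\Sigma_r(p)\lesssim p(r)$, and therefore so does the sum, uniformly in $N$. Moreover, $r^{1-\beta}p(r)$ is increasing up to a constant factor. We prove by induction that
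\begin{equation}\label{boot}
\|u_j'-p\|_{p+f}+\|x_j'-\Lambda_j\|_{\Lambda_j}\le\delta_0,\qquad \|B_j\|_{C^{k+3}}\le f,
\end{equation}
where $\delta_0$ is a small constant. For $j=0$ this holds because the mean of $p$ is $O(h^{1-\beta})$.

\emph{Estimating the graph.} Assume \eqref{boot}. Then $x_j'\sim\Lambda_j$ and $|x_j(\xi)-x_j(0)|\sim|\xi|\Lambda_j(\xi)$. The function $r\Lambda_j(r)$ grows at least like $r^\beta$ and at most like $r$. Hence $x_j$ and its inverse map each annulus into a bounded number of annuli, if in the variable $\alpha$ we use the center $x_j(0)$ and the inner radius $\lambda\sim\lambda_N\Lambda_j(0)$. Composition with $x_j$ therefore preserves the sums $\Sigma_r$ up to constants, with $r$ corresponding to $r\Lambda_j(r)$.

Define the weight in the variable $\alpha$ by
\[
w(r\Lambda_j(r))=p(r)/\Lambda_j(r)+f .
\]
It is admissible because $r^{1-\beta}p\Lambda_j^{-\beta}$ is increasing up to a constant factor. It also satisfies $\sum rw(r)\lesssim f$ and $w\Lambda_j\lesssim p+f$. We have $m_j'\circ x_j=u_j'/x_j'+B_j'\circ x_j$ and
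\[
E_r(u_j'/x_j')\lesssim\frac{E_r(u_j')}{\Lambda_j(r)}+\frac{(p(r)+f)\,E_r(x_j')}{\Lambda_j(r)^2}.
\]
Sum over the radii $r'\ge r$, grouping them by the dyadic size of $\Lambda_j(r')$. By \eqref{boot}, each group contributes $O((p(r)+f)/\Lambda_j(r)+f)$, and there are $O(M)$ groups. Thus $\|m_j'\|_w\lesssim M$, and Lemma~\ref{step} applies.

\emph{Estimating $B_{j+1}$.} On $[-s_{j+1},0]$ the graph has height $A\lesssim h^{-\beta/8}f$. Since $z_*(\cdot,0)$ is symmetric and $m_0$ is odd, $L_1m_0=L_2m_0=0$. Conservation of angular impulse and energy then gives $|L_1m|+|L_2m|\lesssim A^2$ on this interval. Proposition~\ref{base}(b) and \eqref{crude} imply that
\[
\|m\|_{H^{-1}}\lesssim h^{1-\beta}+TA^2|\log h|\lesssim h^{1-3\beta/2}.
\]
By \eqref{R}, $B_{j+1}$ differs from $m_{j+1}-m_0$ by the sum of the terms $m_{i+1}-\U(-s_{i+1},-s_i)m_i$. Each is $O(\Delta_i^2A^2|\log h|)$ in $H^{-1}$, so $\|B_{j+1}\|_{H^{-1}}\lesssim h^{1-3\beta/2}$ as well. On the other hand, \eqref{R} gives $\|B_{j+1}\|_{H^r}\lesssim_r1$ for every $r$. Interpolation with $r$ large yields $\|B_{j+1}\|_{C^{k+3}}\lesssim h^{1-7\beta/4}$, which is less than $f$ for small $h$.

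\emph{Estimating $u_{j+1}$ and $x_{j+1}$.} Lemma~\ref{step} gives
\begin{align*}
u_{j+1}&=u_j+\bigl(Y+B_{j+1}-B_{j+1}\circ(\mathrm{id}+X)\bigr)\circ x_j,\\
x_{j+1}'&=x_j'+a\Delta_ju_j'+x_j'\,\bigl(X'-a\Delta_jm_j'+a\Delta_jB_j'\bigr)\circ x_j .
\end{align*}
The derivative of the first bracket is $O(M\eta)$ in $\|\cdot\|_w$, and the second bracket is $O(\eta)$ in $\|\cdot\|_*$. We sum these equations and use \eqref{prod}, together with $w\Lambda_j\lesssim p+f$ and $s_j(p+f)\lesssim\Lambda_j$. This bounds the first quantity in \eqref{boot} at step $j+1$ by a constant times $h^\beta+\sum M\eta$.

The center satisfies $|x_i(0)|\lesssim Th^{-\beta/8}f\lesssim h^{7\beta/8}$, and $\sum w_0\lesssim|\log h|$. Hence the terms of $\sum M\eta$ that contain $|x_0|$ or $f$ total $O(h^{\beta/2})$. The other terms are bounded by
\[
\sum\Delta_iM^3w_0^{1+c}\lesssim\int_0^T\log^3(2+as\eps)\Bigl(\frac{\eps}{1+as\eps}+f\Bigr)^{1+c}ds\lesssim\eps^c+h^{\beta/2}.
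\]
This closes the induction if $\eps_0$ and $h$ are small.

At the final time, $w_0\lesssim h^{1-3\beta}$ and $\lambda\gtrsim\lambda_N\eps T=h^{3\beta+o(1)}$. Therefore
\[
\|m\|_{C^{k+1}}\lesssim Mw_0\lambda^{-k}\le h^{1-3\beta(k+1)-o(1)}=h^{1/4-o(1)},
\]
which proves Proposition~\ref{backward}.

\section{A resonant patch}\label{sec:res}

In this section, we prove Proposition~\ref{base}. We fix a large even integer $n$ and let $\kappa^2\in[\kappa_0^2,2\kappa_0^2]$, where $\kappa_0\to0$. Put
\[
\nn=(2,n),\qquad\omega=(1-\kappa^2,1),\qquad\varphi=\alpha\nn+t\omega,\qquad z=e^{i(\alpha+\Omega t)}Z(\varphi).
\]
Implied constants may depend on $n$, but exponents denoted by $C$ do not. The amplitude $b$ below will be of the order $\kappa^n$, so $\kappa^{-C}b$ is small when $n$ is large. Functions on $\mathbb T^2$ are measured in analytic norms, on strips of width bounded below independently of $\kappa$. Estimates with a factor $\kappa^{-C}$ include the Lipschitz constant in $\kappa$, on the set of parameters not yet discarded.

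\subsection{Kirchhoff's ellipse}

The ellipse $Z_e=1+\kappa e^{-i\varphi_1}$ is a solution with $\Omega=\omega_1$. By \eqref{g}, its coefficient is
\[
g_e=1+4\kappa\cos\varphi_1+O(\kappa^2).
\]
With $\vartheta=\varphi_1/2$, we have $|z-\tilde z|=|e^{i\vartheta}-e^{i\tilde\vartheta}|\,|1-\kappa e^{-i(\vartheta+\tilde\vartheta)}|$. It follows that
\[
\K e^{iq\vartheta}=-|q|^{-1}\bigl(e^{iq\vartheta}+\kappa^{|q|}e^{-iq\vartheta}\bigr).
\]
For even $q\ge4$, a real $2\times2$ change of basis $I+O(\kappa^q)$ diagonalizes the equation $y_t+(\K y)'=0$ on the modes $\pm q$. Their frequencies at fixed $\alpha$ are Love's frequencies $\pm(1+d_q)$, where
\[
d_q=\frac{q\omega_1}2-1-\sqrt{\Bigl(\frac{q\omega_1}2-1\Bigr)^2-\kappa^{2q}}\;\approx\;\frac{\kappa^{2q}}{q-2}.
\]
The coefficients of $e^{\pm i\varphi_1}$ evolve by the nilpotent matrix $i\kappa^2\left(\begin{smallmatrix}1&1\\-1&-1\end{smallmatrix}\right)$.

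After this change of basis, write a mode with $\pm q\ge4$ as a multiple of $e^{ij\alpha}e^{\pm i\varphi_2}$, and give it the label $j=q\mp n$. Give $e^{\pm i\varphi_1}$ the label $0$. If $y_j$ collects the coefficients with label $j$, then the linearized equation on the ellipse is
\[
\dot y_j=iA^0_jy_j,\qquad A_j^0=\operatorname{diag}(d_{n+j},-d_{n-j}).
\]
Here entries $d_q$ with $q<4$ are omitted, and $A_0^0$ also contains the nilpotent block. Thus the blocks have size four for $j=0$, size two for $0<|j|\le n-4$, and size one otherwise. For a function on $\mathbb T^2$, the component $y_j$ contains only harmonics $e^{il\cdot\omega t}$ with $\nn\cdot l=j$.

We impose conditions of the form
\begin{equation}\label{mel}
|l\cdot\omega+\lambda-\lambda'|\ge2^{-\nu}\kappa^3(1+|l|+|j|+|j'|)^{-5}
\end{equation}
for all $l\in\mathbb Z^2\setminus\{0\}$ and all eigenvalues $\lambda,\lambda'$ of given blocks $A_j,A_{j'}$. Suppose that these eigenvalues are real and small, with Lipschitz constants at most $1/4$ in $\kappa^2$. Then \eqref{mel} is automatic for $l_1=0$. For $l_1\ne0$, the divisor has slope at least $1/2$ in $\kappa^2$. Hence \eqref{mel} discards a set of values of $\kappa^2$ of measure $O(2^{-\nu}\kappa_0^3)$.

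We first impose \eqref{mel} for $A^0$ with $\nu=0$. Divisors with $0<|l|\le\kappa^{-1}$ are at least $\kappa^2/2$. So, on analytic functions and with a fixed loss of strip, one division costs only $O(\kappa^{-2})$.

\subsection{A forced family}

To avoid dividing by $d_n$, we add an external harmonic flow $\mu\mathcal V$ to \eqref{cd}, where $\bar{\mathcal V}=ie^{i(1-n\Omega)t}z^{n-1}$. Its normal component is $\im(\bar\tau\mathcal V)=\sin\varphi_2+O(\kappa)$. Since this flow is incompressible and irrotational, \eqref{g} and \eqref{lin} remain valid.

\begin{lemma}\label{exist}
For $|b|\le\kappa_0^C$, the forced equation has a solution $(Z,\Omega,\mu)$ that is holomorphic in $b$ and equals $(Z_e,\omega_1,0)$ at $b=0$. For real $b$, the Fourier coefficients of $Z$ are real. The derivative at $b=0$ has normal component $y=\cos\varphi_2+O(\kappa^n)$. Replacing $b$ by $-b$ shifts $\varphi_2$ by $\pi$ and changes the sign of $\mu$.
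\end{lemma}

\begin{proof}
We use Newton's method with an approximate inverse, as in \cite{zehnder}. Let $\mathcal E$ be $z_t$ minus the total velocity. If $Z$ has real coefficients, then the tangential part of $\mathcal E$ is even in $\varphi$ and the normal part is odd. We look for a correction $\delta z=\tau(X+iy/J^2)$ with $X$ odd and $y$ even. The calculation leading to \eqref{lin} uses the equation only to replace $\tau_t$ by the derivative of the velocity. So, up to terms bilinear in $\mathcal E'$ and $\delta z$, the linearized problem is
\begin{align}
\omega\cdot\partial_\varphi y+(\K y)'&=F_1+\delta\mu\,\im(\bar\tau\mathcal V)-\delta\Omega\,\im(i\bar\tau z),\label{n1}\\
\omega\cdot\partial_\varphi X&=gy+\D y+F_2+\delta\mu\,\re(\mathcal V/\tau)-\delta\Omega\,\re(iz/\tau),\label{n2}
\end{align}
with $F_1$ odd and $F_2$ even.

Consider \eqref{n1} on the ellipse, with $\delta\Omega$ given. The harmonics with $l\ne0$ are determined by \eqref{mel}. For $l=0$, the coefficient of $\cos\varphi_1$ is found by dividing by $2\kappa^2$. We set the coefficient of the Love mode $\cos\varphi_2$ equal to zero, and use $\delta\mu$ to solve its equation. The harmonics that are independent of $\alpha$ have divisors bounded below, except for the mean of $y$, which we set equal to zero.

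The inequality $|l\cdot\omega|\le1$ implies that $|l|\lesssim1+|\nn\cdot l|$. Hence this inverse loses only a factor $\kappa^{-C}$ and $C$ derivatives in the direction $\nn$. For $Z$ near $Z_e$, the change in $\K$ has the kernel $\pi^{-1}\log|(z-\tilde z)/(z_e-\tilde z_e)|$, which gains any fixed number of such derivatives. A Neumann series therefore solves \eqref{n1} whenever $Z-Z_e$ and a fixed number of its derivatives are smaller than $\kappa^C$ on the current strip.

Next, we choose $\delta\Omega$ so that the right-hand side of \eqref{n2} has mean zero. To find its coefficient, differentiate the family of ellipses in $\kappa$. Since $iZ_e+2\partial_{\varphi_1}Z_e$ represents the tangent $\tau$, the variation $\delta\Omega=1$, $\delta Z=-\kappa^{-1}\partial_\kappa Z_e$ at fixed $\omega$ changes $\mathcal E$ by $-\tau$. A dilation, which does not change $\mathcal E$, removes the mean of its normal component. So the coefficient of $\delta\Omega$ has modulus one at the ellipse, and is close to this nearby. We then find $X$ from \eqref{n2} and \eqref{mel}.

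Start from the ellipse plus $b$ times the solution of the homogeneous problem whose Love mode $\cos\varphi_2$ has coefficient one. The initial error is $e_0=O(\kappa^{-C}b^2)$. If the strip is reduced by a constant times $2^{-\nu}$ at step $\nu$, then
\[
e_{\nu+1}\lesssim2^{C\nu}\kappa^{-C}e_\nu^2 .
\]
The iteration converges for $|b|\le\kappa_0^C$, and the corrections stay in the neighborhood required above. Each step is holomorphic in $b$, Lipschitz in $\kappa$, and respects the stated symmetry.
\end{proof}

\subsection{Removal of the forcing}

\begin{lemma}\label{coef}
We have $\mu=\mu_1b+\mu_3b^3+O(\kappa^{-C}b^5)$, where
\[
\mu_1=d_n(1+O(\kappa^2)),\qquad \mu_3=-\tfrac12n(3n-7)+o(1).
\]
The coefficient of $\cos\varphi_2$ in $g$ is $-(4(3n-7)+o(1))b+O(\kappa^{-C}b^3)$.
\end{lemma}

\begin{proof}
The remainders follow from Cauchy's estimates and the symmetry in $b$. The formula for $\mu_1$ is the equation for the Love mode in \eqref{n1}. The factor $1+O(\kappa^2)$ is an explicit analytic function of $\kappa$.

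For the other coefficients, use the coordinates $\Phi$ of the ellipse, rotated through the angle $(\Omega-\omega_1)t$. The boundary is a graph $bm_1+b^2m_2+\cdots$, and the particles are at $\alpha+bX_1+\cdots$. Their velocity in the $\alpha$-direction is $bv_1+b^2v_2+\cdots$, where $v_2$ includes the effect of the rotation. We expand \eqref{graph} and \eqref{particle}, with $m_1=\cos\varphi_2+O(\kappa^n)$. The forcing $\mu_1b$, the remainder in $m_1$, and the action of $\D$ on wave numbers near $n$ or $2n$ are $O(\kappa^{n-C})$ relative to the terms retained, and can be ignored.

A divisor of the order $\kappa^2$ affects only three terms, and each has a source of the order $\kappa$. The harmonic $4\kappa\cos\varphi_1$ of $g_e$ produces the first two:
\[
m_2\ni-\frac{n-1}\kappa\cos(2\varphi_2-\varphi_1),\qquad
X_1\ni\frac2\kappa\sin(\varphi_2-\varphi_1),
\]
with relative errors $o(1)$. The third is the harmonic $\cos\varphi_1$ of $m_2$. It is determined together with $\Omega$, as in Lemma~\ref{exist}, and we get
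\begin{equation}\label{m2}
m_2=O(\kappa^{-1}),\qquad \Omega-\omega_1=O(b^2)+O(\kappa^{-C}b^4).
\end{equation}

At the order $b^3$, the equation for the harmonic $\varphi_2$ says that $-\mu_3/n$ is, up to $o(1)$, the coefficient of $\cos\varphi_2$ in the flux of \eqref{graph}. The first term above contributes $-(n-1)$ to this coefficient, through $g_em_1m_2$. The third term and the rotation contribute only through the mean $\langle v_2\rangle$. The particle displacement is a bounded function on $\mathbb T^2$, so
\[
\langle v_2\rangle=-\langle X_1v_1'\rangle .
\]
Since $v_1\ni2\kappa\cos(\varphi_2-\varphi_1)$, the second term above contributes $2(n-2)$ to this mean. Altogether, the small divisors contribute $-n(n-3)+o(1)$ to $\mu_3$.

The remaining terms converge, as $\kappa\to0$, to the corresponding terms for the disk. Their sum is the coefficient of $b^2$ in the frequency $\omega_2$ of an unforced wave
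\[
Z=1-be^{-i\varphi_2}+Z_1e^{i\varphi_2}+\cdots,\qquad \varphi_2=n\alpha+\omega_2t .
\]
We compute it from the holomorphy conditions
\[
\oint(\bar z-i\bar z_t)z^q\,dz=0\quad(q\ge0),\qquad \oint\bar z_tz^{-q}\,dz=0\quad(q\ge1).
\]
For $q=2n$ they show that there are no second harmonics at the order $b^2$. The first condition with $q=0$ and $q=n$ gives, to leading order,
\[
\Omega=1-(n-1)b^2,\qquad Z_1=\tfrac12(n-1)(n-2)b^3 .
\]
The second condition with $q=n$ gives $(\Omega-\omega_2)b=Z_1$. Hence $\omega_2=1-\frac12n(n-1)b^2+\cdots$. Adding $-\frac12n(n-1)$ to $-n(n-3)$ gives $\mu_3$.

For the same wave on the disk, \eqref{g} gives $g=1-4(n-1)b\cos\varphi_2+O(b^2)$. On the ellipse, the large term in $X_1$ adds $b(X_1g_e'-2g_eX_1')$. Its coefficient of $\cos\varphi_2$ is $(8-8(n-2)+o(1))b$, and the total is $-4(3n-7)b$, as claimed.
\end{proof}

By Lemma~\ref{coef} and the implicit function theorem, $\mu$ has a zero $b=b(\kappa)>0$ with
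\[
b^2=\frac{(2+o(1))\,d_n}{n(3n-7)}\sim\kappa^{2n}.
\]
It is Lipschitz in $\kappa$, with constant $O(\kappa^{n-C})$. This zero gives a solution $z_*$ of \eqref{cd} with $Z=1+O(\kappa)$. Its coefficient $g$ is even and analytic on $\mathbb T^2$. Integrating the Fourier series of $g$ and using \eqref{mel}, we obtain Proposition~\ref{base}(a) with $a=(2(3n-7)+o(1))b$.

\subsection{Linear stability}

In the basis introduced above, the equation $y_t+(\K y)'=0$ on $z_*$ is
\[
\dot y=i(A^0+P)y,\qquad P_{jj'}(t)=\sum_{\nn\cdot l=j-j'}P_{jj'l}\,e^{il\cdot\omega t}.
\]
The matrices $P_{jj'l}$ are real, and $A^0+P$ changes sign under the reflection $(q,l)\mapsto(-q,-l)$. Since the change in $\K$ has an analytic kernel,
\[
\|P\|_\varsigma:=\sum e^{\varsigma(|l|+|j|+|j'|)}|P_{jj'l}|=O(\kappa^{-C}b)
\]
for some fixed $\varsigma>0$. We remove $P$ by a quadratic reducibility scheme of the usual kind (compare \cite{eliasson}). Given constant blocks $A_j$, one step is the substitution $y\mapsto(I+\Theta)y$, where
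\begin{equation}\label{hom}
(l\cdot\omega)\Theta_{jj'l}-A_j\Theta_{jj'l}+\Theta_{jj'l}A_{j'}=P_{jj'l}\qquad(l\ne0).
\end{equation}
The terms with $l=0$ have $j=j'$, and are added to $A_j$. Reality and the reflection symmetry are preserved.

Perform two steps using $A^0$ in \eqref{hom}. The result is $\dot y=i(A+P)y$, with $A-A^0=O(\kappa^{-C}b)$ and $P=O(\kappa^{-C}b^3)$. To continue, we need to control the spectra of the blocks of size greater than one.

\emph{The blocks of size two.} Let $0<|j|\le n-4$. The eigenvalues of $A_j^0$ differ by at least $\|A_j^0\|$, and
\[
\|A_j^0\|\ge d_{n-2}\sim\kappa^{-4}b^2 .
\]
Consider the linearization of the graph equation in the coordinates of the ellipse, as in Lemma~\ref{coef}. It is a power series in $b$. Its first-order coefficient is $O(1)$, and has no term with $l=0$ in this block because it is odd under $\varphi_2\mapsto\varphi_2+\pi$. Its second-order coefficient is $O(\kappa^{-1})$, by \eqref{m2}.

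Second-order perturbation theory involves one division. It therefore gives a pair of approximate solutions $\mathsf V(t)e^{it\mathsf M}$, with error $O(\kappa^{-C}b^3)$, where
\[
\mathsf M=A_j^0+O(\kappa^{-2}b^2).
\]
Here $\mathsf V$ is quasi-periodic and within $O(\kappa^{-C}b)$ of the two basis vectors with label $j$. A variation $\delta m$ of the graph corresponds to $y=(1+X')\,\delta m\circ(\mathrm{id}+X)$, where $X=O(\kappa^{-C}b)$ is the particle displacement. Apply this map and the two substitutions to $\mathsf V$, and take the $l=0$ coefficient of its equation. We get
\[
A_j\mathsf V_0=\mathsf V_0\mathsf M+O(\kappa^{-C}b^3),\qquad \mathsf V_0=I+O(\kappa^{-C}b).
\]
Hence $\|A_j-A_j^0\|=o(\|A_j^0\|)$. This remains true after further changes of size $O(\kappa^{-C}b^3)$. The real matrix $A_j$ thus has two real eigenvalues and uniformly independent eigenvectors. The Lipschitz constants of the eigenvalues are bounded by a multiple of that of $A_j$, which is small.

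\emph{The block of size four.} By the reflection symmetry, $A_0$ exchanges even and odd vectors. Shifting the phases of $Z$ gives two exact solutions of the linearized equation,
\[
v_i=\im\bigl(\bar\tau_*\,e^{i(\alpha+\Omega t)}\partial_{\varphi_i}Z\bigr),\qquad i=1,2 .
\]
They are odd on $\mathbb T^2$, and $v_1/\kappa$, $-v_2/b$ are close to $\sin\varphi_1$, $\sin\varphi_2$. Their $l=0$ coefficients therefore form a uniformly independent basis of the odd vectors with label $0$. The $l=0$ coefficient of the equation $\dot v_i=i(A+P)v_i$ shows that $A_0$ is $O(\|P\|_\varsigma)$ on the odd vectors. We transfer this part of $A_0$ to $P$, now and after every later step. Then $A_0$ vanishes on odd vectors, so $A_0^2=0$ and its only eigenvalue is zero.

\emph{Convergence.} At step $\nu$, impose \eqref{mel} for the current blocks. Each block is either uniformly diagonalizable or has square zero. So \eqref{hom} can be solved with a loss of $2^{C\nu}\kappa^{-C}$ if $\varsigma$ is reduced by a constant times $2^{-\nu}$. The sizes of the remainders satisfy $e_{\nu+1}\lesssim2^{C\nu}\kappa^{-C}e_\nu^2$, and the scheme converges. The discarded values of $\kappa^2$ have total measure $O(\kappa_0^3)$, so some remain.

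Fix one of them. We obtain a quasi-periodic change of variables that is bounded on $H^{-1}$, has a bounded inverse, and reduces the equation to $\dot y_j=iA_jy_j$. The limiting divisors are nonzero, since $e_\nu$ decays faster than $2^{-\nu}$. The flows $e^{itA_j}$ are uniformly bounded for $j\ne0$. For $j=0$, the even part is constant and the odd part grows linearly, at a rate proportional to the even part. This proves the first assertion of Proposition~\ref{base}(b).

For the second assertion, it is enough to show that $L_1y$ and $L_2y$ determine the even part of $y_0$. The functionals $y\mapsto\int y\,\partial_\alpha^{-1}v_i\,d\alpha$ are conserved, because $\K$ is symmetric. They are quasi-periodic and the divisors are nonzero, so in the reduced variables they are constant and involve only $y_0$. They are independent, and they vanish on odd vectors by parity. Hence they determine the even part. Finally, up to sign,
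\[
\tfrac12\partial_\alpha|z_*|^2=2v_1+nv_2,\qquad
\partial_\alpha\psi_*=(\omega_1-2\Omega)v_1+(1-n\Omega)v_2 .
\]
The determinant of these combinations is $2-n\omega_1\ne0$, so $L_1$ and $L_2$ span the same space of functionals. Duhamel's formula for the odd part of $y_0$, and for $y_j$ with $j\ne0$, now gives Proposition~\ref{base}(b). This completes the proof of Theorem~\ref{main}.

\begin{thebibliography}{99}
\bibitem{bhm} M.~Berti, Z.~Hassainia and N.~Masmoudi, Time quasi-periodic vortex patches of Euler equation in the plane, \emph{Invent. Math.} \textbf{233}, 2023.

\bibitem{bc} A.~L.~Bertozzi and P.~Constantin, Global regularity for vortex patches, \emph{Comm. Math. Phys.} \textbf{152}, 1993, 19--28.

\bibitem{biello} J.~Biello and J.~K.~Hunter, Nonlinear Hamiltonian waves with constant frequency and surface waves on vorticity discontinuities, \emph{Comm. Pure Appl. Math.} \textbf{63}, 2010, 303--336.

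\bibitem{brownfield} J.~Brownfield, Stability of the Rankine vortex and perimeter growth in vortex patches, arXiv:2511.09772.

\bibitem{chhmm} J.~C.~Cantero, T.~Hmidi, H.~Houamed, M.~Maga\~na and J.~Mateu, Instantaneous loss of $C^1$ and $C^1$-Dini boundary regularity for 2D Euler vortex patches, arXiv:2612.34984.

\bibitem{chemin} J.-Y.~Chemin, Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{26}, 1993, 517--542.

\bibitem{cgm} C.~Collot, T.-E.~Ghoul and N.~Masmoudi, Singularity formation for Burgers' equation with transverse viscosity, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{55}, 2022.

\bibitem{cdg} A.~Constantin, D.~Dritschel and P.~Germain, On the onset of filamentation on two-dimensional vorticity interfaces, arXiv:2410.07807.

\bibitem{cmz} D.~C\'ordoba, L.~Mart\'inez-Zoroa and F.~Zheng, Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\mathbb R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$, arXiv:2308.12197.

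\bibitem{dritschel} D.~G.~Dritschel, The repeated filamentation of two-dimensional vorticity interfaces, \emph{J. Fluid Mech.} \textbf{194}, 1988, 511--547.

\bibitem{dcg} D.~G.~Dritschel, A.~Constantin and P.~Germain, The onset of filamentation on vorticity interfaces in two-dimensional Euler flows, arXiv:2410.09610.

\bibitem{dej} T.~D.~Drivas, T.~M.~Elgindi and I.-J.~Jeong, Twisting in Hamiltonian flows and perfect fluids, arXiv:2305.09582.

\bibitem{eliasson} L.~H.~Eliasson, Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation, \emph{Comm. Math. Phys.} \textbf{146}, 1992, 447--482.

\bibitem{hi} J.~K.~Hunter and M.~Ifrim, Enhanced life span of smooth solutions of a Burgers-Hilbert equation, \emph{SIAM J. Math. Anal.} \textbf{44}, 2012, 2039--2052.

\bibitem{hmsz} J.~K.~Hunter, R.~C.~Moreno-Vasquez, J.~Shu and Q.~Zhang, On the approximation of vorticity fronts by the Burgers-Hilbert equation, \emph{Asymptot. Anal.} \textbf{129}, 2022.

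\bibitem{kl} A.~Kiselev and X.~Luo, Illposedness of $C^2$ vortex patches, \emph{Arch. Ration. Mech. Anal.} \textbf{247}, 2023.

\bibitem{love} A.~E.~H.~Love, On the stability of certain vortex motions, \emph{Proc. London Math. Soc.} \textbf{25}, 1893, 18--42.

\bibitem{mb} A.~J.~Majda and A.~L.~Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2002.

\bibitem{sv} T.~C.~Sideris and L.~Vega, Stability in $L^1$ of circular vortex patches, \emph{Proc. Amer. Math. Soc.} \textbf{137}, 2009, 4199--4202.

\bibitem{zehnder} E.~Zehnder, Generalized implicit function theorems with applications to some small divisor problems, I, \emph{Comm. Pure Appl. Math.} \textbf{28}, 1975, 91--140.
\end{thebibliography}

\end{document}
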